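\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{prop}[theorem]{\indent Proposition}
\numberwithin{equation}{section}
\def\Fp{\mathbb{F}_p}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\UU{\mathcal{U}}
\def\wt{\widetilde}
\def\ad{\mathrm{ad}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\title{Semi-direct products and stable isomorphism\\ in Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Write $K(G)$ for the field of invariants of the regular representation of a finite group $G$ over a field $K$. We construct a finite group $G$ and a finite $G$-module $H$ with the following property. Every field $\mathbb{C}(H^N\rtimes G)$ is retract rational over $\mathbb{C}(G)$, but these fields fall into infinitely many stable isomorphism classes over $\mathbb{C}$. Unramified cohomology cannot distinguish them. They are separated by a new birational invariant, a $p$-adic substitute for the Galois lattice that Swan used over $\mathbb{Q}$.
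\end{abstract}

\section{Introduction}

For a finite group $G$ and a field $K$, let $K(G)$ be the field of $G$-invariant rational functions on the regular representation. Noether's problem is to decide when $K(G)$ is rational over $K$. Two extensions of $K$ are stably isomorphic if they become $K$-isomorphic after finitely many variables are adjoined to each. All faithful representations of $G$ give stably isomorphic fields. The following reduction theorem is our starting point.

\begin{theorem}\label{t1.1} {\bf (Kang and Plans \cite[Theorem 1.1]{KP})}
If $H$ is abelian of exponent $e$ and $\zeta_e\in K$, then $K(H\times G)$ is rational over a $K$-isomorphic copy of $K(G)$.
\end{theorem}

Kang and Plans ask what happens for semi-direct products \cite[Example 2.4]{KP}. Two kinds of obstruction are relevant. The first kind, such as the unramified Brauer group of Saltman and Bogomolov \cite{Sa1,Bo}, works over $\mathbb{C}$ and does rule out some semi-direct products \cite{Sa3}. It does not change under a retract rational extension. The second kind is Swan's \cite{Sw}: a Galois lattice, taken modulo permutation lattices. It can distinguish a field from a retract rational extension of it, but it is trivial over $\mathbb{C}$. Recently Gong, Liang and Xu \cite{GLX} found a complex variety that is retract rational and not stably rational. Their proof degenerates the variety in a complex family, whereas the fields $\mathbb{C}(G)$ have no moduli.

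We show that Noether's problem over $\mathbb{C}$ has an obstruction of the second kind. Fix a prime $p\ge 31$ with $p\equiv 1\pmod 3$. In Section 2 we construct a group $G$, whose order is three times a power of $p$, and an $\Fp[G]$-module $H$ of dimension $p-1$. Put $G_N=H^N\rtimes G$ for $N\ge 0$.

\begin{theorem}\label{t1.2}
If $\operatorname{char}K=0$, $\zeta_p\in K$ and $M\le N$, then $K(G_N)$ is retract rational over $K(G_M)$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{t1.3}
There is a constant $C$ with the following property. If $K$ is any field of characteristic zero, and $K(G_N)$ and $K(G_M)$ are stably isomorphic over $K$, then $N\le 3M+C$.
\end{theorem}

The isomorphism is not assumed to preserve any subfield other than $K$. Thus, for $N>C$, the field $K(H^N\rtimes G)$ is not stably rational over any copy of $K(G)$, although the retract version of Theorem \ref{t1.1} holds for this group.

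\begin{theorem}\label{t1.4}
There is an infinite sequence of finite groups whose invariant fields over $\mathbb{C}$ are pairwise not stably isomorphic, although each is retract rational over the preceding one. All these fields have the same unramified cohomology.
\end{theorem}

\begin{proof}
Take the groups $G_{N_i}$ with $N_{i+1}>3N_i+C$, and apply Theorems \ref{t1.2} and \ref{t1.3}.
\end{proof}

We know of no earlier pair of finite groups with this property. Our fields have nonzero unramified Brauer group, and the proof uses this. We do not decide whether a retract rational $\mathbb{C}(G)$ must be stably rational, nor the case of $\mathbb{Z}/p\rtimes\mathbb{Z}/q$ singled out in \cite{KP}.

Here is the idea. Over suitable $p$-adic fields, a very wildly ramified $G$-extension has a differential form attached to it. The form is defined up to a cube root of unity, and it does not change along rational curves. Its three values replace the missing Galois action. We use them to count intersections of rational curves with divisors modulo $p$. This gives a finite $\mu_3$-module, which a blow-up changes only by a permutation module.

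Several ingredients have earlier sources. The Sylow $p$-subgroup of $G$ is of the type used in \cite{Sa1,Bo}. Reduction modulo $p$ was applied to Noether's problem in \cite{AV}. Erol and Valloni \cite{EV} obtain unramified forms from vanishing symbols in characteristic $p$; our Lemmas \ref{l3.4} and \ref{l3.5} are mixed characteristic analogues of their estimates, in the spirit of \cite{BK}. Tensor forms are used to obstruct $R$-triviality in \cite{FL}. The norm on forms is Temkin's \cite{Te}. Comparing the multiplicities of two conjugate characters is the classical test for norm one tori, used also in \cite{GLX}.

Theorem \ref{t1.2} is proved in Section 2, and Theorem \ref{t1.3} in Sections 3--5.

\medskip
Standing notations. Retract rationality is as in \cite{Sa2}, and $\zeta_n$ is a primitive $n$-th root of unity. A valued field $F$ has valuation ring $\OO_F$ and residue field $\bar F$. We write $Y(F)/R$ for the set of $R$-equivalence classes. For smooth projective varieties in characteristic zero, this set is a birational invariant \cite[Proposition 10]{CS1}, so it is functorial for rational maps. It has one element if $Y$ is retract rational. Refined intersection products are those of \cite{Fu}.

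\section{Proof of Theorem \ref{t1.2}}

We use two known results.

\begin{theorem}\label{t2.1} {\bf (\cite[Theorem 1]{HK})}
Suppose that a finite group $\Gamma$ acts faithfully on a field $L$ and semi-linearly on a finite-dimensional $L$-vector space $V$. Then $L(V)^\Gamma$ is rational over $L^\Gamma$.
\end{theorem}

\begin{theorem}\label{t2.2} {\bf (\cite[Proposition 9.1]{CS2}, \cite{Sa2})}
The norm one torus of a separable field extension of prime degree is retract rational.
\end{theorem}

\begin{proof}[\indent Proof of Theorem \ref{t1.2}] ~

Step 1. Let $E_+$ and $E_-$ be two copies of the space of polynomials of degree less than $14$ over $\Fp$, and put $E=E_+\oplus E_-$. Choose $w\in\Fp^\times$ of order $3$, and let $\sigma$ act on $E_\pm$ by $w^{\pm1}$. Put $\Gamma=E\rtimes\langle\sigma\rangle$.

Let $S\subset\bigwedge^2E^*$ be spanned by $\bigwedge^2E_+^*$, $\bigwedge^2E_-^*$ and the elements $(f,g)\mapsto f(i)g(i)$ of $E_+^*\otimes E_-^*$, for $i\in\Fp$. It is $\sigma$-stable and spanned by decomposable forms. Over any field of characteristic $p$,
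\begin{equation}\label{e2.1}
\text{no plane is isotropic for all the forms in } S.
\end{equation}
Indeed, such a plane would be spanned by nonzero $f\in E_+$ and $g\in E_-$, and $fg$ would have $p>26$ roots.

The space $S\cap(E_+^*\otimes E_-^*)$ has dimension $27$. There are at most $p^{168}$ matrices of size $14$ and rank at most $6$, and $168+27<14^2$. Hence there is $\beta\in E_+^*\otimes E_-^*$ such that
\begin{equation}\label{e2.2}
\text{every alternating form in } \beta+S \text{ has rank at least } 8.
\end{equation}
Choose bases $\chi_1,\dots,\chi_{14}$ of $E_+^*$ and $\chi_{15},\dots,\chi_{28}$ of $E_-^*$ such that $\beta'=\chi_1\wedge\chi_{15}$ is not in $S$. Both $\beta$ and $\beta'$ are $\sigma$-invariant.

\medskip
Step 2. Let $\Sigma$ be the set of pairs $(\chi,\chi')$ in $E^*$ with $0\ne\chi\wedge\chi'\in S$. These pairs embed $E$ in $(\Fp^2)^\Sigma$. Let $\mathcal{H}\to\Fp^2$ be the Heisenberg group of order $p^3$, acting on $K^p$ in the usual way. Let $Q\subset\mathcal{H}^\Sigma$ be the inverse image of $E$, and let $\sigma$ permute the factors. Define
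\[
G=Q\rtimes\langle\sigma\rangle,\qquad V=(K^p)^\Sigma,\qquad P=(\PP^{p-1})^\Sigma .
\]
Then $G$ acts faithfully on $V$, and $G/\mu_p^\Sigma=\Gamma$ acts faithfully on $P$. The invariants of $\mu_p^\Sigma$ in $K(V)$ are generated over $K(P)$ by the $p$-th power of one coordinate from each factor. By Theorem \ref{t2.1}, $K(V)^G$ is rational over $K(P)^\Gamma$.

\medskip
Step 3. Let $\Gamma$ act on the set $\Fp$, with $e\in E$ acting by $i\mapsto i+\chi_1(e)$ and $\sigma$ by $i\mapsto wi$. Thus $\Gamma$ permutes the coordinates of
\[
T=\{(y_i)_{i\in\Fp}:\textstyle\prod y_i=1\}\subset\mathbb{G}_m^p .
\]
Define $H$ to be the $p$-torsion subgroup of $T$. It is the kernel of the equivariant isogeny
\[
\mathbb{G}_m^p\to T\times\mathbb{G}_m,\qquad (x_i)\mapsto\big((x_i^p/\textstyle\prod_j x_j)_i,\ \prod_j x_j\big).
\]
The group $G_N$ acts faithfully on $V\oplus(K^p)^N$. By Theorem \ref{t2.1},
\begin{equation}\label{e2.3}
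K(G_N)\text{ is stably isomorphic to } K(P\times T^N)^\Gamma .
\end{equation}
In the same way, $K(G_N)$ is stably isomorphic over $K(G_M)$ to the function field of the $(N-M)$-th power of a norm one torus of degree $p$. Apply Theorem \ref{t2.2}.
\end{proof}

\section{Proof of Theorem \ref{t1.3}: marked points}

A stable isomorphism is defined over a finitely generated field. So it suffices to prove Theorem \ref{t1.3} for one algebraically closed field of characteristic zero and infinite transcendence degree. From now on $K$ is such a field, spherically complete for an absolute value with $|K^\times|=\mathbb{R}_{>0}$. Its valuation ring is $\OO$, and its residue field $k$ has characteristic $p$.

We replace $P$ by $P\times\PP^m$, where $m\ge2$ is arbitrary and $\Gamma$ acts trivially on the new factor. Let $P^\circ$ be the free locus of $\Gamma$. Put $U=P^\circ/\Gamma$ and $\wt U=P^\circ/E$, so that $\wt U\to U$ is an \'etale cubic cover. Let $X\to P/\Gamma$ be a projective resolution which is an isomorphism over $U$.

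A point of $\wt U$ over a field $L$ gives an $E$-torsor, hence Kummer classes $a_\chi\in L^\times/L^{\times p}$ for $\chi\in E^*$. We write $a_i=a_{\chi_i}$. The symbols $(a_\chi,a_{\chi'})$ define a homomorphism $\gamma\mapsto[\gamma]$ from $\bigwedge^2E^*$ to $\Br(\wt U)$. It kills $S$, because the twist of $P$ by the torsor has a rational point.

\begin{lemma}\label{l3.1}
Let $\operatorname{Spec}L[[t]]\to P/\Gamma$ have its generic point in $U$ and its closed point outside $U$. If $D\subset\Gamma$ is the monodromy group over $L((t))$, then $|D\cap E|\le p$.
\end{lemma}

\begin{proof}
Lift the arc to $P$ over the splitting field, and let $z$ be its closed point. For $d\in D$, the point $dz$ is a Galois conjugate of $z$. So $D$ normalizes the stabilizer of $z$, which is nontrivial. A subgroup of order $3$ is its own normalizer in $\Gamma$. We may therefore assume that some $e\ne0$ in $E$ fixes $z$.

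Suppose that $e$ acts nontrivially on the factor indexed by $(\chi,\chi')$. This component of $z$ is one of the $p$ fixed points of $e$. It is a $K$-point, so it is fixed by every $d\in D\cap E$. This forces $(\chi\wedge\chi')(e,d)=0$. By \eqref{e2.1}, $D\cap E\subset\langle e\rangle$.
\end{proof}

We next construct an integral model. Choose $\varpi$ with $\varpi^2=\zeta_p-1$, and put
\[
\varepsilon=|\varpi|^p,\qquad c=|p|^{21/10}.
\]
Then $|p|=\varepsilon^{2-2/p}$, and $c<\varepsilon^4$ because $p>21$. The monic polynomial $\Psi(z)=((1+\varpi z)^p-1)/\varpi^p$ is integral and reduces to $z^p$. Its roots form a finite flat group scheme $\mathcal{M}$ under multiplication of $1+\varpi z$, with fibres $\mu_p$ and $\alpha_p$. For integral $x$, the $\mathcal{M}$-torsor $\Psi(z)=x$ extends the Kummer torsor of $1+\varpi^px$.

Consider the symbol algebra with $u^p=1+\varpi^px$, $v^p=1+\varpi^py$ and $vu=\zeta_puv$, where $x,y$ are integral. The elements $u'=(u-1)/\varpi$ and $v'=(v-1)/\varpi$ satisfy $v'u'-u'v'=uv$. They generate an Azumaya order, whose reduction is the central simple algebra
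\begin{equation}\label{e3.1}
[\bar x,\bar y]:\qquad u'^p=\bar x,\quad v'^p=\bar y,\quad v'u'-u'v'=1 .
\end{equation}
This algebra splits if $\bar x$ is a $p$-th power. For $x=y=0$ the order is $M_p(\OO)$, and $\mathcal{M}^2$ acts on it by rescaling $u$ and $v$. The other orders are its twists.

Put $\mathcal{E}=E\otimes\mathcal{M}$ and $\mathcal{G}=\mathcal{E}\rtimes\langle\sigma\rangle$. The action of $\Gamma$ on $P$ now extends to an action of $\mathcal{G}$ on a product $\mathcal{P}$ of projective spaces over $\OO$. Let $\UU$ and $\wt\UU$ be the quotients of the free locus of $\mathcal{G}$ by $\mathcal{G}$ and by $\mathcal{E}$. They are smooth quasi-projective models of $U$ and $\wt U$.

\begin{lemma}\label{l3.2}
Let $(\bar x_i)$ be an $\mathcal{E}_k$-torsor over a field $\kappa\supset k$, and suppose that the $d\bar x_i$ span a space of dimension at least $2$. Then every $\kappa$-point of the twist of $\mathcal{P}_k$ lies in the free locus.
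\end{lemma}

\begin{proof}
Suppose that $e\in E\otimes\kappa$ is a nonzero tangent vector of the stabilizer. On the algebra $[\bar x_\chi,\bar x_{\chi'}]$ it acts by the commutator with $b=\chi(e)v'-\chi'(e)u'$. So $b$ has an eigenvalue in $\kappa$, and $b^p=\chi(e)^p\bar x_{\chi'}-\chi'(e)^p\bar x_\chi$ lies in $\kappa^p$. Hence, for every derivation $\partial$, the vector $(\partial\bar x_i)$ is orthogonal under $S$ to the Frobenius transform of $e$. This contradicts \eqref{e2.1}. If the stabilizer has order $3$, the torsor is isomorphic to its $\sigma$-conjugate. Then $d\bar x_i=w^{\pm1}d\bar x_i$ for all $i$, which is impossible.
\end{proof}

In particular $\wt\UU_k$ is nonempty. Its generic point defines a valuation of $K(\wt U)$, which we call the Gauss valuation. Let $F_0$ be the henselization.

\begin{lemma}\label{l3.3}
{\rm(i)} Every class in $\Br(\wt U)$ has the form $[\gamma]$. If $\gamma$ is $\sigma$-invariant, then $[\gamma]$ comes from a $p$-torsion class in $\Br(X)$.

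{\rm(ii)} Over both $K(\wt U)$ and $F_0$, the index of $[\gamma]$ is $\min_{s\in S}p^{\operatorname{rank}(\gamma+s)/2}$.
\end{lemma}

\begin{proof}
(i) The complement of $P^\circ$ has codimension at least $2$. So $P^\circ$ has constant units, trivial Brauer group, and a free Picard group on which $E$ acts trivially. By the Hochschild--Serre spectral sequence, $H^2(E,K^\times)=\bigwedge^2E^*$ maps onto $\Br(\wt U)$. An invariant class descends to $U$ by corestriction. By Lemma \ref{l3.1} it vanishes over the completion at each divisor of $X\setminus U$, so it extends to $X$.

(ii) The minimum is an upper bound, since $S$ is killed. The twist of $\mathcal{P}_k$ by the torsor $(x_i)$ over $k(x_1,\dots,x_{28})$ dominates $\wt\UU_k$. It is a product of Severi--Brauer varieties, whose classes generate the image of $S$. Over $k(x_1,\dots,x_{28})$, a form of rank $2j$ gives the quotient ring of the $j$-th Weyl algebra, by \eqref{e3.1}. This has index $p^j$. The index reduction formula \cite{SV} now gives the lower bound over $\bar F_0$, hence over $F_0$.
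\end{proof}

Call a valued field $F\supset K$ \emph{smooth} if it is an unramified algebraic extension of the henselization of some $K(y_1,\dots,y_d)$ for the Gauss norm. Call it \emph{admissible} if moreover $\bar F$ is separably closed. By the stability theorem \cite{Ku}, a finitely generated valued extension of $K$ has smooth henselization exactly when its transcendence degree equals that of its residue extension. Finite extensions of admissible fields are admissible and have degree a power of $p$. All embeddings of valued fields will be isometric and $K$-linear.

For smooth $F$, the lattice $\Omega^j_{\OO_F/\OO}$ defines a norm on $\Omega^j_F=\Omega^j_{F/K}$, and $\|dg\|\le|g|$. An embedding $F\subset F'$ does not increase norms, and it preserves them if $\bar F'/\bar F$ is separable. The trace of a finite extension does not increase norms either. Indeed, written in a basis of $\Omega^j_{\OO_F/\OO}$, an integral form over $F'$ has coefficients in the ideal generated by the minors of the inverse Jacobian matrix. This ideal lies in the inverse different.

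For a $K$-scheme $B$, let $B^{\ad}$ be the set of points of $B$ equipped with an absolute value on the residue field whose strict henselization is admissible. We give it the Berkovich topology. For a regular form $\omega$,
\begin{equation}\label{e3.2}
\{b\in B^{\ad}:\|\omega\|_b<c\}\text{ is open.}
\end{equation}
To see this, write $\omega$ near such a point as a sum of terms $g_0\,dg_1\wedge\dots\wedge dg_j$ with $|g_0\cdots g_j|<c$ at the point. If $F$ is admissible, the Gauss norms of all radii on $F(t)$ form a path from $0$ to $\infty$ in $(\PP^1_F)^{\ad}$. We call it the \emph{Gauss path}. Its residue fields are separable over $\bar F$.

\begin{lemma}\label{l3.4}
Let $F$ be smooth and $a,b\in F^\times$.

{\rm(i)} Suppose that $\pi\in K$, $|p|<|\pi|\le1$ and $\|\dlog a\|\le|\pi|$. Then $a$ is a $p$-th power times a unit $1+\pi x$ with $x\in\OO_F$. Equality $\|\dlog a\|=|\pi|$ holds exactly when $\bar x\notin\bar F^p$.

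{\rm(ii)} Suppose that $(a,b)=0$ and that $\|\dlog a\|,\|\dlog b\|\le r$, where $\varepsilon\le r\le 1$. Then $\|\dlog a\wedge\dlog b\|\le|p|\,r^{2/p}$.
\end{lemma}

\begin{proof}
(i) Scale $a$ to be a unit. Since $\OO_F$ is ind-\'etale over a localization of $\OO[y]$, we can write $a\equiv\sum_{0\le\alpha_i<p}b_\alpha^py^\alpha\pmod p$. The maximum of $|b_\alpha|^p$ over $\alpha\ne0$ equals $\|da\|$ whenever either number exceeds $|p|$. If $|\pi|<1$, divide by $b_0^p$.

(ii) The bound is trivial when both norms are at most $\varepsilon$. So assume $\|\dlog a\|=r=|\pi|^p$. By (i), we may take $a$ and $b$ to be units with $a=1+\pi^px$, $\bar x\notin\bar F^p$ and $|b-1|\le r$. This changes the wedge product by at most $|p|r$.

Let $u^p=a$. The elements $((u-1)/\pi)^i$, $0\le i<p$, form an orthonormal basis of $F(u)$, and their traces are $\pm p\pi^{-i}$. Thus
\[
|\Tr z|\le|p|\,|\pi|^{1-p}|z|\le|\pi|^{p-1}|z|\qquad(z\in F(u)).
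\]
Since $(a,b)=0$, we have $b=N(1+z)$ with $|z|\le1$. Now $b-1-N(z)$ is the trace of an element of absolute value at most $|z|$. If $|z|>|\pi|$, this gives $|b-1|=|z|^p>r$. So $|z|\le|\pi|$.

A derivation $\partial$ of $\OO_F$ over $\OO$ with $\partial a=0$ extends to $\OO_{F(u)}$ and kills $u$. Therefore
\[
|\partial b/b|=|\Tr(\partial z/(1+z))|\le|p|\,|\pi|^{2-p}.
\]
The norm of the wedge product is $r$ times the supremum of the left side.
\end{proof}

Let $F$ be smooth and $\tilde x\in\wt U(F)$. Choose representatives $a_i$ and put $\theta_i=\dlog a_i$. Let $\varepsilon_1\ge\varepsilon_2\ge\cdots$ be the absolute values of the elementary divisors of $(\theta_1,\dots,\theta_{28})$. For a set $I\subset\{1,\dots,14\}$ with four elements and $1\in I$, put
\[
\eta(\tilde x)=\textstyle\bigwedge_{i\in I}\theta_i .
\]

\begin{lemma}\label{l3.5}
{\rm(i)} We have $\varepsilon_1\varepsilon_2\le|p|$ and $\varepsilon_1\varepsilon_2\varepsilon_3\le|p|^{3/2}$.

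{\rm(ii)} If $\|\eta(\tilde x)\|\ge\varepsilon^4$, then equality holds, $\tilde x\in\wt\UU(\OO_F)$, and $a_1$ is not a $p$-th power.

{\rm(iii)} If $[\beta](\tilde x)$ has index at least $p^4$ and $[\beta'](\tilde x)\ne0$, then $\|\eta(\tilde x)\|=\varepsilon^4$ for some $I$.
\end{lemma}

\begin{proof}
Write $(\theta_i)=\sum\pi_je_j\otimes\omega_j$, with orthonormal $e_j$, orthonormal $\omega_j$, and $|\pi_j|=\varepsilon_j$. By \eqref{e2.1}, some pair in $\Sigma$ has $(\chi\wedge\chi')(\bar e_1,\bar e_2)\ne0$. If $\varepsilon_1\ge\varepsilon$, Lemma \ref{l3.4}(ii) for this pair gives $\varepsilon_1\varepsilon_2\le|p|\varepsilon_1^{2/p}$. This proves (i), since $\varepsilon^2<|p|$. It also gives $\varepsilon_2/\varepsilon\le(\varepsilon_1/\varepsilon)^{2/p-1}$. Hence
\[
\varepsilon_1>\varepsilon\quad\text{implies}\quad\varepsilon_2<\varepsilon\ \text{ and }\ \varepsilon_1\varepsilon_2\varepsilon_3\varepsilon_4<\varepsilon^4 .
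\]
In case (ii), therefore, $\varepsilon_1\le\varepsilon$. We may take $a_i=1+\varpi^px_i$ with $x_i\in\OO_F$, and the $d\bar x_i$ with $i\in I$ are independent. The torsor extends to $\OO_F$, and Lemma \ref{l3.2} applies.

In case (iii), suppose first that $\varepsilon_1>\varepsilon$. Choose $i$ with $\|\theta_i\|=\varepsilon_1$. Over $F(a_i^{1/p})$, every $\theta_j$ has norm at most $\max(|p|,\varepsilon_2)<\varepsilon$. By \eqref{e3.1} this field splits $[\beta]$, which is impossible. So again $a_i=1+\varpi^px_i$. If $d\bar x_1,\dots,d\bar x_{14}$ have rank $j$, the reduction of $[\beta]$ is split by an extension of degree $p^j$. Thus $j\ge4$. Finally $d\bar x_1\ne0$, because $[\beta']\ne0$.
\end{proof}

Fix $I$, and let $F$ be admissible. We identify two $4$-forms if their difference has norm less than $c$. By Lemma \ref{l3.5}(i), $\eta(\tilde x)$ is then independent of the representatives $a_i$. A point $x\in X(F)$ is \emph{marked} if it lies in $U$ and its lifts satisfy $\|\eta(\tilde x)\|\ge c$. It is \emph{good} if $\|\eta(\tilde x)\|=\varepsilon^4$. The \emph{markings} of a marked point are the forms $\eta(\tilde x)$ attached to its three lifts. Changing the lift multiplies $\eta$ by $w^{\pm4}$ modulo $p$. So the markings form one free orbit under $\mu_3\subset K^\times$.

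Let $F\subset F'$ be admissible. A point that becomes marked, or good, over $F'$ is already so over $F$. A marking over $F$ remains one over $F'$ exactly when its norm remains at least $c$.

\begin{prop}\label{p3.6}
Points of $X(F)$ which are $R$-equivalent have the same markings.
\end{prop}

\begin{proof}
Step 1. For $i,j,l\in I$ and $x\in U(F)$, put $\Theta(x)=\theta_i\wedge\theta_j\wedge\theta_l$. Modulo forms of norm at most $|p|^2$, this is independent of all choices, by Lemma \ref{l3.5}(i) and $w^3=1$. Put $\Theta(x)=0$ outside $U$. We claim that $\Theta(f(0))=\Theta(f(\infty))$, to this precision, for every $f:\PP^1_F\to X$.

We may assume that $f$ meets $U$. Let $\wt C\to\PP^1_F$ be the induced smooth cubic cover. Apply Weil reciprocity \cite[Section 7.4]{GS} on $\wt C$ to the Milnor symbol $\{a_i,a_j,a_l,t\}$, and then apply $\dlog$, which turns norms into traces.

At a place not above $U$, Lemma \ref{l3.1} shows that $a_i,a_j,a_l$ are locally powers of one element, up to $p$-th powers. So the residue is divisible by $p^2$. At a place above $U$, the orders of the three functions are divisible by $p$. If $t$ is a unit there, the residue contributes $p$ times an integral combination of forms such as $\theta_i\wedge\theta_j\wedge\dlog t$. This has norm at most $|p|^2$ by Lemma \ref{l3.5}(i). The places above $0$ and $\infty$ contribute $\pm3(\Theta(f(0))-\Theta(f(\infty)))$. Traces do not increase norms, so the claim follows.

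\medskip
Step 2. Evaluate forms on four generic derivations, and use the Gauss norm. Then $\eta$ is the determinant of a matrix of size $4$, and $\eta^3$ is the determinant of its adjugate. The entries of the adjugate are values of the forms $\Theta$, of norm at most $|p|^{3/2}$. If $x$ is marked and $x'$ is $R$-equivalent to it, Step 1 therefore shows that $x'\in U$ and
\[
\prod_{\zeta\in\mu_3}\|\eta(\tilde x')-\zeta\eta(\tilde x)\|\le|p|^{2+9/2}<c^3 .
\]
So one factor is less than $c$.
\end{proof}

\section{Proof of Theorem \ref{t1.3}: a birational invariant}

A \emph{marked scheme} is a $K$-scheme $Z$ of finite type, with a morphism to a smooth projective variety $Y$ and a rational map $Y\dashrightarrow X$. A point of $Z(F)$ gives a class in $X(F)/R$. By Proposition \ref{p3.6}, we may speak of its markings, and of its being good.

Let $A(Z)$ be the set of rules $\phi$ which assign a value $\phi(z,\omega)\in\Fp$ to every admissible $F$, every $z\in Z(F)$ and every marking $\omega$ of $z$, subject to two conditions.

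(a) The value is unchanged under every embedding $F\to F'$ for which $\omega$ remains a marking.

(b) Let $B$ be a smooth curve over a field of finite transcendence degree over $K$, with a morphism $B\to Z$ and a form $\omega\in\Omega^4_{B/K}(B)$. Then $\phi(b,\omega)$ is locally constant on the set of $b\in B^{\ad}$ at which $\omega$ is a marking.

In (b) the valuation on the ground field of $B$ is allowed to vary. The set $A(Z)$ is an algebra under pointwise operations, it is contravariant in $Z$, and $\mu_3$ acts on it through $\omega$. Here is the basic example. On the normalization of $X$ in $K(\wt U)$, let
\begin{equation}\label{e4.1}
\phi_0(\tilde x,\omega)=1\text{ if }\omega=\eta(\tilde x),\qquad\phi_0(\tilde x,\omega)=0\text{ otherwise.}
\end{equation}
Condition (b) follows from \eqref{e3.2}, applied to the three forms $\omega-\zeta\eta$.

Let $\alpha=\sum n_zz$ be a zero-cycle on $Z_F$. Suppose that all its points are $R$-equivalent in $Y$, over their residue fields, to one point $\xi\in Y(F)$ with marking $\omega$. Put
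\[
\phi(\alpha,\omega)=\sum_{z\in Z(F)}n_z\,\phi(z,\omega).
\]
The omitted closed points have degree divisible by $p$. So this sum is compatible with proper push-forward. It also satisfies (a): the rational points into which an omitted point may split have equal values, and their number is divisible by $p$.

\begin{lemma}\label{l4.1}
Let $B'\to B$ be a finite flat morphism of curves as in {\rm(b)}, let $B'\to Z$ be a morphism, and let $\omega$ be a $4$-form on $B$. Let $M\subset B^{\ad}$ be a set on which $\|\omega\|\ge c$. Suppose that $\omega$ is a marking at every point above $M$ where its norm is at least $c$. Then $b\mapsto\phi([B'_b],\omega)$ is locally constant on $M$.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_n$ be the points above $b$, with local degrees $d_i$. If $p\nmid d_i$, the residue extension is separable, so $\omega$ is a marking at $b_i$. Thus $\phi([B'_b],\omega)=\sum d_i\phi(b_i,\omega)$, summed over the points where $\omega$ is a marking.

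Choose disjoint neighbourhoods of the $b_i$. By (b) and \eqref{e3.2}, we may assume that on each of them $\phi$ is either constant where it is defined, or nowhere defined. By continuity of roots, the fibre over a nearby point lies in these neighbourhoods and has total degree $d_i$ in the $i$-th one. The points omitted from the sum have degree divisible by $p$, so the sum is unchanged.
\end{proof}

Now let $Y$ be a smooth projective marked variety and $\xi\in Y(F)$ a marked point. Say that a proper $F$-scheme $W$ over $Y$ lies \emph{in the class of $\xi$} if all its points, over all admissible extensions of $F$, map to points $R$-equivalent to $\xi$. Suppose also that $W\to Y$ factors through $Z$. Apply Lemma \ref{l4.1} along the Gauss path, to the normalization of a curve in $W$ and a rational function on it. We find that
\begin{equation}\label{e4.2}
\phi(\,\cdot\,,\omega)\text{ is well defined on }CH_0(W).
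\end{equation}

A \emph{weighted divisor} on $Y$ is a triple $\lambda=(D,\delta,\phi)$, where $D$ is a projective scheme over $Y$, $\delta\in CH_{\dim Y-1}(D)$ and $\phi\in A(D)$. For $W$ in the class of $\xi$ and $\alpha\in CH_1(W)$, the refined product $\alpha\cdot\delta$ lies in $CH_0(W\times_YD)$. Define
\[
\lambda(\alpha,\omega)=\phi(\alpha\cdot\delta,\omega).
\]
This vanishes if the support of $\alpha$ has no $F$-point. Weighted divisors pull back along morphisms of smooth projective varieties, and the projection formula holds.

\begin{lemma}\label{l4.2}
Let $Z$ be a smooth marked variety, and $W\to Z$ a smooth projective morphism whose fibres over admissible fields are rational. Let $W\to Y$ be a morphism inducing the same markings as $W\to Z$. Let $\ell$ be a cycle class on $W$ of relative dimension one. Then $(z,\omega)\mapsto\lambda(\ell_z,\omega)$ belongs to $A(Z)$.
\end{lemma}

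\begin{proof}
Condition (a) is clear. Given $B\to Z$ as in (b), represent $\ell_B\cdot\delta$ by a one-cycle on $W_B\times_YD$. Its restriction to a point $b$ is $\ell_b\cdot\delta$. The vertical components restrict to zero. Apply Lemma \ref{l4.1} to the normalizations of the others.
\end{proof}

A \emph{test curve} is a morphism $f:\PP^1_F\to Y$ in the class of $\xi$. Each weighted divisor defines a function of pairs $(f,\omega)$, where $f$ is a test curve and $\omega$ is a marking of $\xi$. Let $\Lambda(Y,\xi)$ be the space of these functions. It is an $\Fp[\mu_3]$-module. To control it under blow-ups we need the following finiteness result.

\begin{prop}\label{p4.3}
Let $Z$ be a smooth projective marked variety and $F$ an admissible field. The restrictions of the elements of $A(Z)$ to the good points of $Z(F)$ form a finite-dimensional algebra.
\end{prop}

\begin{proof}
We use the following consequence of \cite[Theorem 11.1.1 and Section 14.1]{HL}. A semi-algebraic set over $K$ retracts onto a finite complex, by a homotopy which preserves Abhyankar points and whose image consists of such points. Hence its $K$-points fall into finitely many classes, where two points are equivalent if they are joined by a path of admissible points.

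\medskip
Step 1. Blow-ups with smooth centres are surjective on $F$-points. So we may assume that the markings come from a morphism $Z\to X$. A point with a marking is then a point of $Z\times_X\wt U$, with marking $\eta$. By Lemma \ref{l3.5}(ii), the good points lie in a compact subset of the analytification of this variety.

After passing to a finite cover by open sets, we have a smooth affine variety $Z_1\subset\mathbb{A}^n$ on which $\eta$ is a regular form. We must treat the good points of $Z_1$ with integral coordinates.

A splitting of the normal bundle gives an \'etale neighbourhood of $Z_1$ in $\mathbb{A}^n$ with a retraction $r$ onto $Z_1$. By Hensel's lemma, for small $\epsilon>0$, it defines $r$ on the closed $\epsilon$-neighbourhood $\mathcal{N}$ of the integral points of $Z_1$. Both $\mathcal{N}$ and $r$ are semi-algebraic. We regard $\eta$ and $\phi\in A(Z)$ as defined on $\mathcal{N}$ through $r$.

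The coefficients of $\eta$ are bounded analytic functions, and $\|dg\|\le|g|$. So after decreasing $\epsilon$, any two points $x,x'$ of $\mathcal{N}$ over an admissible field with $|x-x'|\le\epsilon$ satisfy $\|\eta(x)-\eta(x')\|<c$. Apply (b) along the path from $x$ to $x'$ in the line joining them. This gives
\begin{equation}\label{e4.3}
\phi(x)=\phi(x')\quad\text{if $x$ is marked and }|x-x'|\le\epsilon .
\end{equation}

\medskip
Step 2. Let $d$ be the transcendence degree of $F$. Choose $\rho_0<1$ with $\varepsilon^4\rho_0^4\ge c$, and an integer $e\ge1$ with $\rho_0^e\le\epsilon$. A good integral point $z$ spreads out to a smooth affine $\OO$-scheme of relative dimension $d$. Expand it at a general closed point of the special fibre. We get $z(y)\in\OO[[y_1,\dots,y_d]]^n$, such that some coefficient of $z^*\eta$ has absolute value $\varepsilon^4$ at the origin.

The Gauss norms of radius $\rho\in[\rho_0,1]$ form a path which ends at the given valuation. Along it $\|z^*\eta\|\ge\varepsilon^4\rho^4\ge c$. By (b), $\phi(z)$ is the value of $\phi$ at radius $\rho_0$. By \eqref{e4.3}, we may then replace $z(y)$ by its truncation in degree $e$.

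\medskip
Step 3. Let $\mathcal{T}$ be the set of polynomial maps $q$ of degree at most $e$ which send the closed polydisc of radius $\rho_0$ into $\mathcal{N}$, and for which some coefficient of $q^*\eta$ has absolute value $\varepsilon^4$ at the origin. By quantifier elimination $\mathcal{T}$ is semi-algebraic. For an admissible point $q$ of $\mathcal{T}$, let $\Phi(q)$ be the value of $\phi$ at the image under $q$ of the Gauss point of radius $\rho_0$.

Add to $q$ a generic polynomial map of degree $e$ whose coefficients are Gauss variables of radius $\epsilon$. By \eqref{e4.3} this does not change $\Phi(q)$. It is a continuous operation, with values in the space of valuations on the function field of the coefficients. So $\Phi$ is locally constant, by (b).

The $K$-points of $\mathcal{T}$ therefore fall into finitely many classes, independent of $\phi$, on each of which $\Phi$ is constant. By Step 2 these constants determine $\phi$ on the good points.
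\end{proof}

Fix a nontrivial character $\nu:\mu_3\to\Fp^\times$. When $\Lambda(Y,\xi)$ is finite-dimensional, put
\[
e_\nu(Y,\xi)=\dim\Lambda(Y,\xi)^{\nu}-\dim\Lambda(Y,\xi)^{\nu^{-1}},
\]
where the superscripts denote eigenspaces.

\begin{prop}\label{p4.4}
Let $Y$ be a smooth projective variety, marked by a rational map $Y\dashrightarrow X$, and let $\xi$ be good. Transport the markings and the class of $\xi$ to a smooth projective variety birational to $Y$. Then finite-dimensionality of $\Lambda$ is preserved, and so is $e_\nu$.
\end{prop}

\begin{proof}
By weak factorization \cite{AKMW}, it suffices to treat the blow-up $\pi:Y'\to Y$ of a smooth subvariety $Z$. Let $\bar A$ be the algebra of restrictions of $A(Z)$ to the $F$-points in the class of $\xi$. By Proposition \ref{p4.3} it is a finite-dimensional algebra of $\Fp$-valued functions. Its primitive idempotents form a basis permuted by $\mu_3$, so its two nontrivial eigenspaces have the same dimension. It remains to construct an exact sequence
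\[
0\to\Lambda(Y,\xi)\xrightarrow{\ \pi^*\ }\Lambda(Y',\xi)\to\bar A\to0 .
\]
Every test curve lifts to $Y'$, so $\pi^*$ is injective. The next map evaluates $\lambda$ on a line in the fibre over $z$. It lands in $\bar A$ by Lemma \ref{l4.2}, and it kills the image of $\pi^*$. It is onto, since it sends the exceptional divisor with weight $\phi\in A(Z)$ to $-\phi$.

Suppose that $\lambda=(D,\delta,\phi)$ is in its kernel. Viewing $D$ as a scheme over $Y$ gives a weighted divisor $\pi_*\lambda$. For a test curve $f'$ in $Y'$ and $f=\pi f'$, we have $(\pi_*\lambda)(f,\omega)=\lambda(\pi^![\PP^1],\omega)$. The class $\pi^![\PP^1]-[f']$ in $CH_1(\PP^1\times_YY')$ has degree zero over $\PP^1$. So it is a combination of lines in fibres. Those over $F$-points are killed by hypothesis, and the others have no $F$-point. Hence $\lambda=\pi^*\pi_*\lambda$ in $\Lambda(Y',\xi)$.
\end{proof}

\section{Proof of Theorem \ref{t1.3}: computing the invariant}

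Let $\tau$ be the cyclic shift of coordinates. The map $z\mapsto\tau z/z$ is an $E$-equivariant isomorphism $\mathbb{G}_m^p/\mathbb{G}_m\to T$. Choose a smooth projective $\Gamma$-equivariant compactification $\bar T$ of $T$ on which the inverse extends to a morphism $\bar T\to\PP^{p-1}$.

Let $X_N$ be a projective resolution of $(P\times\bar T^N)/\Gamma$ which is an isomorphism above $U$. By \eqref{e2.3}, its function field is stably isomorphic to $K(G_N)$. We choose $X$ so that the unit section extends to a morphism $s:X\to X_N$.

The varieties $X$ and $X_N$ have the markings defined in Section 3, for some set $I$. We call these their \emph{own} markings. An unknown birational map will supply other markings, which we call the \emph{given} ones. The modules $\Lambda$ are formed with the given markings.

Put $C_0=3\dim_{\Fp}\Pic(\wt\UU_k)/p$. This is finite, because by the theorem of the base $\Pic(\wt\UU_k)$ is finitely generated modulo a divisible subgroup. It does not depend on $m$.

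\begin{prop}\label{p5.1}
Give $X$ any structure of marked variety. Suppose that $\xi\in X(F)$ is marked, and is good for the own markings. Then $\dim\Lambda(X,\xi)\le C_0$.
\end{prop}

\begin{proof}
In this proof, extensions $F'$ of $F$ are admissible and have $\bar F'/\bar F$ separable. Fix an own marking of $\xi$. It selects a lift $\tilde x\in\wt\UU(\OO_{F'})$ of every point $x\in X(F')$ in the class of $\xi$. By \eqref{e3.2}, these lifts vary continuously along the Gauss path of any test curve.

\medskip
Step 1. We construct a way to move points. On each factor $\PP(W)$ of $\mathcal{P}$, the bundle $W\otimes\OO(1)$ is equivariant and has the Euler section. The sum of these bundles descends to a vector bundle $\mathcal{V}$ on $\UU$ with a section $v_0$. A vector $v\in\mathcal{V}_x$ with no zero component defines a point of the twist of $\mathcal{P}$ by the torsor at $x$. Let $[v]$ be its image in $\mathcal{P}/\mathcal{G}$. Then $[v_0(x)]=x$.

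Choose an ample line bundle $\mathcal{L}$ on $\UU$, generated by sections $l_0,\dots,l_j$. Choose $a\in\OO_F$ with $\bar a\notin\bar F^p$, and a large power $q$ of $p$. The section $\sum a^il_i^q$ vanishes at no $\bar F'$-point. Divide a generating set of sections of $\mathcal{V}\otimes\mathcal{L}^q$ by it. We obtain rational sections $v_1,\dots,v_n$ of $\mathcal{V}$ over $\OO_F$, which are regular and generate $\mathcal{V}$ at every $\bar F'$-point. For Gauss variables $y=(y_1,\dots,y_n)$ put
\[
x_y=[\,v_0(x)+\textstyle\sum y_iv_i(x)\,].
\]

\medskip
Step 2. We compare the two kinds of markings. Let $L$ be any admissible field, and let $\tilde x\in\wt U(L)$ be marked and good for the own markings. The twist $\mathcal{P}_{\tilde x}$ is a product of projective spaces over $\OO_L$. Its Gauss point is $R$-equivalent to $\tilde x$ and induces the Gauss valuation on $K(\wt U)$.

The field $\bar F_0$ is separably closed in $\bar L(\mathcal{P}_{\tilde x})$, since $\mathcal{P}_k\to\mathcal{P}_k/\mathcal{E}_k$ is purely inseparable. The given markings of the Gauss point of $\mathcal{P}_{\tilde x}$ come from $L$. Hence the cubic cover defining the given markings already splits over $F_0$. By density, some $\omega_0\in\Omega^4_{K(\wt U)}$ represents a given marking at the Gauss valuation. Fix such a form. Its pull-back to the Gauss point of $\mathcal{P}_{\tilde x}$ determines a given marking $\omega(\tilde x)$ of $\tilde x$. This construction is compatible with field embeddings.

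We claim that $\omega(\tilde x)=\omega(\tilde\xi)$ for every selected lift $\tilde x$ in the class of $\xi$. Let $x$ run along the Gauss path of a test curve over $F'$. The points $\tilde x_y$ form a continuous path, and all induce the Gauss valuation on $K(\wt U)$. The three conditions $\|\omega_0-\zeta\omega(\tilde\xi)\|<c$ partition this path into open sets. This proves the claim.

\medskip
Step 3. Let $f$ be a test curve. Let $F'$ be the strict henselization of $F(y)$, and define a test curve over $F'$ by $f'(t)=f(t)_y$.

Let $t\in\PP^1(F')$, and let $\bar x$ be the reduction of $f(t)$. It has transcendence degree at most one over $\bar F$. So $\bar y$ has transcendence degree at least $n-1$ over $\bar F(\bar x)$. Since the $v_i$ generate $\mathcal{V}$, this has two consequences.

(1) The reduction of $f'(t)$ lies over a point of codimension at most one in $\UU_k$. The codimension is zero unless $\bar x$ is transcendental over $\bar F$.

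(2) In every summand of $\mathcal{V}$, the vectors $v_0$ and $\sum y_iv_i$ are independent at $f(t)$. Here we use that the summands have rank at least $3$.

By (2), $(t,(u_0:u_1))\mapsto[u_0v_0+u_1\sum y_iv_i]$ is defined at every $F'$-point of $\PP^1\times\PP^1$. By Lemma \ref{l3.1} it sends these points into $U$. Resolving it as a map to $X$ therefore introduces only curves without $F'$-points. So $\lambda(f,\omega)=\lambda(f',\omega)$ for every weighted divisor $\lambda$.

\medskip
Step 4. Suppose that the selected lift of $f'(t)$ reduces to the generic point of a prime divisor $\bar D$ of $\wt\UU_k$. By (1), the subfield $F(t)$ of $F'$ has a transcendental residue field, which is separable over $\bar F$. By the stability theorem its valuation ring is a local ring of a smooth curve over $\OO_F$.

So $t$ has an open residue disc $\Delta$, on which the lift of $f'$ is given by integral power series. This lift is the selected one at all $F'$-points of $\Delta$, since the reduction of $\eta/\varpi^{4p}$ depends only on the reduction of the point. The reduced formal arc is not contained in $\bar D$, because at its generic point $\bar y$ is independent of $\bar x$. Let $n_\Delta$ be its order of contact with $\bar D$. Define
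\[
\mu_{\bar D}(f)=\sum_\Delta n_\Delta\in\Fp ,
\]
summing over all such discs, and extend $\mu$ linearly to divisors on $\wt\UU_k$.

Let $D_0$ be a prime divisor of $\wt U$ whose closure contains $\bar D$. Choose \'etale coordinates at the generic point of $\bar D$, one of which reduces to an equation of $\bar D$. After henselization, Weierstrass preparation gives an equation of $D_0$ which is a monic polynomial in this coordinate. Its irreducible factors $g_v$ correspond to the valuations $v$ of $K(D_0)$ centred at the generic point of $\bar D$. The function $g_v\circ f'$ has $n_\Delta\deg g_v$ geometric zeros in $\Delta$. This shows that the sum defining $\mu_{\bar D}$ is finite. It also shows that, counting multiplicities,
\begin{equation}\label{e5.1}
\#\{F'\text{-rational zeros of }g_v\circ f'\text{ in }\Delta\}\equiv n_\Delta\deg g_v\pmod p .
\end{equation}

\medskip
Step 5. Fix $\zeta\in\mu_3$ and the given marking $\omega=\zeta\omega(\tilde\xi)$. Let $\lambda=(D,[D],\phi)$ with $D$ integral. By (1), $\lambda(f',\omega)=0$ unless the image of $D$ is a divisor meeting $U$. In that case the $F'$-points of $f'$ meet this divisor only at its generic point, above which $D$ is finite \'etale.

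The selected lift of such an intersection point induces one of the valuations $v$ of Step 4. Let $\tilde x_v$ be the corresponding point over the strict henselization of $v$. By (a) and Step 2, the weight of the intersection point is the value of $\phi$ on the fibre of $D$ over $\tilde x_v$, with marking $\zeta\omega(\tilde x_v)$. It depends only on $v$. Call it $\phi_v$, and put $\phi_v=0$ for valuations which never occur. By \eqref{e5.1} and Step 3,
\[
\lambda(f,\omega)=\sum_{\bar D}\Big(\sum_{v\text{ centred at }\bar D}\phi_v\deg g_v\Big)\mu_{\bar D}(f).
\]

Finally, $\mu$ kills principal divisors. Indeed, lift $\bar g\in k(\wt\UU_k)^\times$ to $g\in K(\wt U)$. By \eqref{e5.1}, $\mu_{\operatorname{div}\bar g}(f)$ counts the rational zeros and poles of $g$ on the selected sheet of the cubic cover of $f'$. This is the value on $\operatorname{div}g$ of the rule \eqref{e4.1} for the own markings. It vanishes by \eqref{e4.2}.

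Thus, for each of the three markings $\omega$, the functions $\lambda(\,\cdot\,,\omega)$ lie in a quotient of $\Pic(\wt\UU_k)/p$.
\end{proof}

\begin{prop}\label{p5.2}
{\rm(i)} Give $X_N$ any structure of marked variety. If $\xi$ is marked, and is good for the own markings, then $\dim\Lambda(X_N,\xi)\le3N+C_0$.

{\rm(ii)} Give $X_N$ its own markings. Let $F$ be the strict henselization of $F_0$, and let $\xi\in X_N(F)$ be the generic point of the unit section. Then $\xi$ is good, and $e_\nu(X_N,\xi)\ge N-C_0$ for a suitable $\nu$.
\end{prop}

\begin{proof}
Step 1. Above $\wt U$, each of the $N$ factors $\bar T$ maps to a projective bundle. Let $h_i$ be the hyperplane class from the $i$-th factor, and put $\ell_i=h_i^{p-2}\prod_{j\ne i}h_j^{p-1}$. In a fibre, $\ell_i$ is the class of a general line in the $i$-th factor.

The fibres over $U(F)$ are rational, so we may assume that $\xi$ lies on the unit section. Select lifts $\tilde x$ by an own marking, as before. For a weighted divisor $\lambda$ put
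\[
\psi_i(\omega)=\lambda((\ell_i)_{\tilde x},\omega).
\]
By Lemma \ref{l4.2}, applied along Gauss paths, this is the same for all $x\in U(F)$ in the class of $\xi$. We obtain a $\mu_3$-linear map
\[
\psi:\Lambda(X_N,\xi)\to\Fp^{3N}.
\]

\medskip
Step 2. Suppose that $\psi(\lambda)=0$. At a point $x\in U(F)$ in the class of $\xi$, the element $a_1$ is not a $p$-th power. So the twisted torus $T_x^N$ is an open subset of $(\PP^{p-1})^N$ which contains all the $F$-points of the fibre. The group $CH_1$ of the fibre is generated by the $\ell_i$ and by curves outside $T_x^N$. Hence $\lambda$ vanishes on it.

Let $f$ be a test curve and $f_0$ its projection to $X$. Let $W$ be a smooth projective model of the pull-back of the $\bar T^N$-bundle along $f_0$, with morphisms to $\PP^1_F$ and to $X_N$. By Theorem \ref{t2.2}, both $W$ and its generic fibre are retract rational. So $W$ lies in the class of $\xi$, and its sections $f$ and $sf_0$ differ in $CH_1(W)$ by vertical curves.

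We have just seen that $\lambda$ kills the vertical curves over $F$-points. The others have no $F$-point. Thus $\lambda(f,\omega)=(s^*\lambda)(f_0,\omega)$. By Proposition \ref{p5.1}, $\dim\ker\psi\le C_0$. This proves (i).

\medskip
Step 3. In case (ii), the $d\bar x_i$ are independent, as they are so on the twist of $\mathcal{P}_k$ used in Lemma \ref{l3.3}. So $\xi$ is good.

The automorphism $\sigma$ of $K(\wt U)$ extends to an isometry of $F$. It fixes $\xi$, sends the lift $\tilde\xi$ to another lift $\tilde\xi'$, and multiplies the markings by some $\zeta\ne1$. The lift $\tilde\xi'$ parametrizes the torus by $z\mapsto\tau^bz/z$, where $1<b<p$ and $b\equiv w^{\pm1}$. The two parametrizations differ by $z\mapsto z\cdot\tau z\cdots\tau^{b-1}z$, which has degree $b$ on a general line. Hence $(\ell_i)_{\tilde\xi'}=b\,(\ell_i)_{\tilde\xi}$ modulo curves without $F$-points. Condition (a) now gives
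\[
\psi_i(\omega)=\lambda((\ell_i)_{\tilde\xi'},\zeta\omega)=b\,\psi_i(\zeta\omega).
\]
So $\mu_3$ acts on the image of $\psi$ through one nontrivial character $\nu$. By Step 2, $\dim\Lambda^{\nu^{-1}}\le C_0$.

Let $\wt X_N$ be the normalization of $X_N$ in its cubic cover, and extend $h_j$ to a divisor class on it. The weighted divisor $(\wt X_N,h_j,\phi_0)$, with $\phi_0$ as in \eqref{e4.1}, has $\psi_i(\eta(\tilde\xi))$ equal to $1$ for $i=j$ and to $0$ otherwise. So $\dim\Lambda^\nu\ge N$.
\end{proof}

\begin{proof}[\indent Proof of Theorem \ref{t1.3}] ~

Step 1. Suppose that $K(G_N)$ and $K(G_M)$ are stably isomorphic. For suitable values of $m$ on the two sides, $X_N$ and $X_M$ are birational. Let $\xi\in X_N(F_0)$ be the generic point of the unit section. Choose $\xi'\in X_M(F_0)$ in the corresponding $R$-equivalence class. We show that $\xi'$ is good for the own markings of $X_M$, with a suitable set $I$.

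The function field of $\wt X_N$ is rational over $K(\wt U)$. So a $p$-torsion class in $\Br(X_N)$ restricts there to some $[\gamma]$, by Lemma \ref{l3.3}(i). Its value at $\xi$ is $[\gamma]$ over $F_0$. Cubic and rational extensions do not change the index of a $p$-torsion class. By Lemma \ref{l3.3}(ii), the index at $\xi$ therefore equals the index over $K(X_N)$.

Apply this to the classes of $\beta$ and $\beta'$ in $\Br(X_M)=\Br(X_N)$. By \eqref{e2.2} and Lemma \ref{l3.3}(ii), their generic indices are at least $p^4$ and $p$. So the same holds for their values at $\xi'$. By Lemma \ref{l3.1}, $\xi'$ lies above $U$. Lift it to the cubic cover, over an extension of degree $1$ or $3$. Lemma \ref{l3.5}(iii) shows that it is good.

\medskip
Step 2. Give $X_N$ its own markings, and transport them to $X_M$. Work over the strict henselization of $F_0$. Propositions \ref{p4.4} and \ref{p5.2} give
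\[
N-C_0\le e_\nu(X_N,\xi)=e_\nu(X_M,\xi')\le\dim\Lambda(X_M,\xi')\le3M+C_0 .
\]
The theorem follows with $C=2C_0$.
\end{proof}

\renewcommand{\refname}{\centering{References}}
\end{document}
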